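\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sm}{\sqrt{\mu}}
\newcommand{\vr}{\varrho}
\newcommand{\pt}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
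\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}.}
\title[Kinetic flow past an obstacle]{Kinetic Flow Past an Obstacle:\\ Optimal Hydrodynamic Error, Wake and Drag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the steady Boltzmann flow past a $C^2$ obstacle in $\R^3$, with Knudsen number $\e$ and velocity $\e\uu$ at infinity. For every Reynolds number outside a locally finite set, we construct a non-negative solution which differs from the local Maxwellian of a Navier--Stokes flow by at most $C\e^2(1+|x|)^{-1}(1+|\uu||x|-\uu\cdot x)^{-1}$, pointwise and up to the wall. At the exceptional Reynolds numbers the bound holds with $\e^{1+\sigma}$, $\sigma>0$, in place of $\e^2$. We also find the far field of the gas and the first correction to the drag. At small Reynolds number they show that the bound is attained in the wake, and that the remainder of the Hilbert expansion is not square integrable.
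\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a gas streaming past a body $\Omega\subset\R^3$. We take $\Omega$ bounded, open and of class $C^2$, with $\Omega^c=\R^3\setminus\overline\Omega$ connected. No convexity is required. If the Mach and Knudsen numbers are both of order $\e\ll1$, the gas should follow a steady incompressible Navier--Stokes flow. Such a flow exists at every Reynolds number \cite{Ler}. It approaches its limit at infinity like $|x|^{-1}$ inside a paraboloidal wake, and like $|x|^{-2}$ away from it \cite{Fin,Bab,Gal}. Our purpose is to show that the error of this approximation has the same shape, with an amplitude smaller by a factor $\e$.

At fixed Knudsen number the kinetic problem was solved for slow flows by Ukai and Asano \cite{UA}; see also \cite{Mas,UYZ}. The limit $\e\to0$ was justified by Esposito, Guo and Marra \cite{EGM} at small Reynolds number, by extending the $L^6$--$L^\infty$ method of \cite{EGKM}. For the fluctuation $f$ defined below, their estimate gives an error $O(\e^{1/2})$ in $L^6$ and $O(1)$ in $L^3$ and $L^\infty$. Recently Dong, Ni and Zhang \cite{DNZ} treated a gas at rest at infinity, driven by a small tangential motion of the wall. Their error is $O(\e^{1/2})$ in $L^6$ and $O(1)$ in $L^{3,\infty}$ and $L^\infty$. For the time dependent problem see \cite{GJ}, and for bounded domains \cite{EGKM,OW}.

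\medskip
We now formulate the problem. Let $n$ be the normal to $\pt\Omega$ pointing into $\Omega$, let $\gamma_\pm=\{(x,v)\in\pt\Omega\times\R^3:\pm v\cdot n>0\}$, and let $M_{\rho,u,T}=\rho(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$. The wall has velocity $\e u_w$ and temperature $T_w=1+\e\theta_w$. Here $u_w,\theta_w$ are restrictions of $C^2$ functions, and $u_w\cdot n=0$. With $M^w=\sqrt{2\pi/T_w}\,M_{1,\e u_w,T_w}$, we look for $F\ge0$ such that
\begin{equation}\label{B}
\begin{cases}
v\cdot\nabla F=\e^{-1}Q(F,F)&\text{in }\Omega^c\times\R^3,\\
F=M^w\int_{v'\cdot n>0}F\,v'\cdot n\dd v'&\text{on }\gamma_-,\\
F\to M_{1,\e\uu,1}&\text{as }|x|\to\infty .
\end{cases}
\end{equation}
The collision operator $Q=Q^+-Q^-$ has cross section $|v-v_*|^\alpha b_0(z)$, where $0\le\alpha\le1$ and $z$ is the cosine of the angle between $\omega$ and $v-v_*$. The function $b_0$ is continuous and even, and $0<b_0(z)\le C|z|$ for $z\neq0$. Hard spheres are included. The case of \cite{EGM} is $u_w=0$, $\theta_w=0$.

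Put $\xi=v-\e\uu$ and $\mu=(2\pi)^{-3/2}e^{-|\xi|^2/2}$, and write $F=\mu+\e\sm f(x,\xi)$. Then \eqref{B} becomes
\begin{equation}\label{Bf}
v\cdot\nabla f+\e^{-1}Lf=\Gamma(f,f),\qquad (1-P_\gamma)f=h_\e:=-\e^{-1}(1-P_\gamma)\sm\quad\text{on }\gamma_-,
\end{equation}
where $\Gamma(f,g)=\frac12\mu^{-1/2}[Q(\sm f,\sm g)+Q(\sm g,\sm f)]$, $Lf=-2\Gamma(\sm,f)$, and
\[
P_\gamma f=M^w\mu^{-1/2}z(f),\qquad z(f)=\int_{v\cdot n>0}f\sm\;v\cdot n\dd\xi .
\]
The expected limit of $f$ is $\iota\bu:=[u\cdot\xi+\frac12\theta(|\xi|^2-5)]\sm$, where $\bu=(u,\theta)$ and $U=\uu+u$ solve
\begin{equation}\label{NS}
\begin{gathered}
U\cdot\nabla U+\nabla P=\vv\Delta U,\qquad\nabla\cdot U=0,\qquad U\cdot\nabla\theta=\kappa\Delta\theta\quad\text{in }\Omega^c,\\
\bu=\bphi_w:=(u_w-\uu,\theta_w)\quad\text{on }\pt\Omega,\qquad \bu\to0\quad\text{as }|x|\to\infty .
\end{gathered}
\end{equation}
The coefficients $\vv,\kappa>0$ are defined in \eqref{visc}.

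\medskip\noindent{\bf Notation.} We set $\lambda=|\uu|$, $\delta=\lambda+\|u_w\|_{C^2}+\|\theta_w\|_{C^2}$ and $\la x\ra=(1+|x|^2)^{1/2}$. The wake weight is
\begin{equation}\label{W}
\vr(x)=1+\inf_{t\ge0}\big(\sqrt t+|x-t\uu|\big),\qquad W=\frac1{\vr(1+\lambda\vr)}\simeq\frac1{\la x\ra(1+\lambda|x|-\uu\cdot x)}.
\end{equation}
Fix $0<\beta<\frac14$. For a positive bounded weight $V(x)$, let $X_V$ be the space with norm
\[
\|f\|_V=\operatorname*{ess\,sup}_{x,\xi}\,\big(V(x)^{-1}+\la\xi\ra^6\big)e^{\beta|\xi|^2}|f(x,\xi)|.
\]
We write $\|f\|_\infty$ when $V=1$, and $|h|_\gamma=\operatorname*{ess\,sup}_{\gamma_-}\la\xi\ra^6e^{\beta|\xi|^2}|h|$. The scalar product of $L^2_\xi$ is $\la\cdot,\cdot\ra$. The projector on $\NN=\operatorname{Null}L$ is $\P$, and $\P^\perp=I-\P$. The collision frequency is $\nu$. Kinetic equations are understood in the sense of distributions. Their bounded solutions have bounded traces, and satisfy Green's formula and Duhamel's formula.

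Let $\Sigma$ be the set of solutions of \eqref{NS} with $|\bu|\lesssim W$. We call $\bu\in\Sigma$ \emph{nondegenerate} if the problem
\begin{equation}\label{LNS}
U\cdot\nabla w+w\cdot\nabla U+\nabla q=\vv\Delta w,\qquad\nabla\cdot w=0,\qquad|w|\lesssim W,
\end{equation}
has no nontrivial solution vanishing on $\pt\Omega$.

\medskip
Our main theorem is the following.

\begin{theorem}\label{main}
Let $\uu\ne0$, $u_w$ and $\theta_w$ be given, of any size.
\begin{enumerate}
\item[(i)] For every sufficiently large $A$ there are $\e_0,C,\sigma>0$ with the following property. For $\e\le\e_0$, problem \eqref{Bf} has a solution with $\|f\|_W\le A$. Every such solution satisfies $F\ge0$ and
\[
\min_{\bu\in\Sigma}\|f-\iota\bu\|_W\le C\e^\sigma .
\]
\item[(ii)] Let $\bu\in\Sigma$ be nondegenerate. For small $\e$ there is exactly one solution in a fixed $X_W$-neighbourhood of $\iota\bu$, and
\begin{equation}\label{rate}
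\|f-\iota\bu\|_W\le C\e .
\end{equation}
\item[(iii)] Replace $(\uu,u_w)$ by $(s\uu,su_w)$. Then $\Sigma$ contains a nondegenerate element for all $s>0$, except for a set which has finitely many points in each bounded interval.
\end{enumerate}
\end{theorem}

In terms of $F$, estimate \eqref{rate} gives
\[
\big|F-M_{1-\e\theta,\,\e U,\,1+\e\theta}\big|\le\frac{C\e^2\,\sm\,e^{-\beta|\xi|^2}}{(1+|x|)(1+|\uu||x|-\uu\cdot x)}\qquad\text{a.e. in }\Omega^c\times\R^3 .
\]
For small data the constants are uniform, down to $\uu=0$.

\begin{theorem}\label{small}
There are $\delta_0,\e_0,C>0$, depending only on $\Omega$, $\beta$ and the cross section, with the following property. If $\delta\le\delta_0$ and $\e\le\e_0$, there are $\bu\in\Sigma$ and a solution $F\ge0$ of \eqref{B} such that
\[
\|\iota\bu\|_W\le C\delta,\qquad\|f-\iota\bu\|_W\le C\delta\e .
\]
If $u_w=0$, $\theta_w=0$ and $\lambda>0$, this is the only solution with $\|f\|_\infty+\|f\|_{L^{7/2}_xL^2_\xi}\le\lambda^{1/2}$.
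\end{theorem}

The third result concerns the force on the body. The kinetic and the fluid forces are
\[
\FF_\e=\e^{-2}\int_{\pt\Omega}\int_{\R^3}v\,(v\cdot n)F\dd v\dd S,\qquad
\FF_0=\int_{\pt\Omega}\big[Pn-\vv(\nabla U+\nabla U^T)n\big]\dd S .
\]

\begin{theorem}\label{drag}
Let $u_w=0$, $\theta_w=0$ and $\uu=\lambda e$, with $|e|=1$ and $\lambda>0$. Let $\bu=(u,0)$ and $f$ be as in Theorem \ref{main}(ii), and let $b_\e=\la f,\xi\sm\ra$.
\begin{enumerate}
\item[(i)] For fixed small $\e$, with $\E$ the Oseen tensor,
\[
b_\e(x)=-\E(x)\FF_\e+O\big(W\vr^{-1}\log\vr+|x|^{-2}\big)\qquad\text{as }|x|\to\infty .
\]
\item[(ii)] As $\e\to0$, $\e^{-1}(b_\e-u)$ converges weakly to the very weak solution $u_1$ of \eqref{LNS} with $u_1=-\kk\,\pt_nU$ on $\pt\Omega$. The constant $\kk>0$ depends only on the cross section. Moreover $\FF_\e=\FF_0+\e\FF_1+o(\e)$, with $\FF_1$ given by \eqref{F1}.
\item[(iii)] Let $U_S$ be the Stokes flow which vanishes on $\pt\Omega$ and tends to $e$. As $\lambda\to0$,
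\[
e\cdot\FF_1=-\lambda\,\kk\,\vv\int_{\pt\Omega}|\pt_nU_S|^2\dd S+o(\lambda).
\]
If $\lambda$ is small and $\e\le\e_0(\uu)$, then $|b_\e-u|\ge c(\uu)\,\e W$ in the far part of a paraboloid around the downstream axis. In particular $b_\e-u\notin L^2(\Omega^c)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\lambda>0$ we have $W\in L^p$ for all $p>2$. Hence \eqref{rate} gives the rate $\e$ in every $L^p$ with $2<p\le\infty$. In the setting of \cite{DNZ}, Theorem \ref{small} gives the rate $\e$ in $L^{3,\infty}\cap L^\infty$. The solution of \cite{EGM} lies in the uniqueness class of Theorem \ref{small}, so it coincides with ours. It is written there as $f=\iota\bu+\e f_2+\e^{1/2}R$ with $\P f_2=0$. Remark 1.2 of \cite{EGM} asks whether $R$ fails to be in $L^2$. By Theorem \ref{drag}(iii) it does, for small $\lambda$ and $\e\le\e_0(\uu)$.
\end{remark}

\begin{remark}
The power of $\e$ in \eqref{rate} is optimal at every Reynolds number. Indeed, \eqref{Bf} shows that $\e^{-2}L[\mu^{-1/2}(F-M_{1-\e\theta,\e U,1+\e\theta})]$ tends to $-\xi\cdot\nabla\iota\bu$ in distributions. This limit is not zero, because $U$ is not a rigid motion. We do not know whether $\sigma=1$ at the exceptional values of $s$. At a degenerate flow a perturbation of size $\e$ may move the solution by a smaller power of $\e$.
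\end{remark}

Everything rests on an estimate for the linear problem
\begin{equation}\label{lin}
v\cdot\nabla f+\e^{-1}Lf=g\quad\text{in }\Omega^c,\qquad(1-P_\gamma)f=h\quad\text{on }\gamma_-,
\end{equation}
in which no power of $\e$ is lost.

\begin{theorem}\label{linear}
Let $\delta\le\Lambda$ and $\e\le\e_0(\Lambda)$. If $\P g=0$, $\nu^{-1}g\in X_{W^2}$ and $|h|_\gamma<\infty$, then \eqref{lin} has a unique solution in $X_W$, and
\[
\|f\|_W\le C(\Lambda)\big(\|\nu^{-1}g\|_{W^2}+|h|_\gamma\big).
\]
\end{theorem}

Let us describe the arguments. At the wall the fluid approximation misses the boundary condition by $O(\e)$, and the energy method loses a power of $\e$ in passing to $L^\infty$. We replace it by a blow-up argument, in the spirit of \cite{AL,AG}. At distance $O(\e)$ from the wall we use a Liouville theorem for the kinetic half space (Section \ref{half}). Its one-dimensional step is the entropy argument for the Milne problem \cite{BCN}. This theorem determines the traces well enough to impose the no-slip condition, in very weak form, at all larger scales (Section \ref{Linfty}). No boundary layer has to be constructed. Compactness at the scale $\e$ comes from the iterated Duhamel formula of \cite{Guo}.

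Far from the body we cut off and use Fourier analysis, as in \cite{Mas,EGM}. We do not expand the solution. Instead we compare the kinetic Green function with the Oseen tensor (Section \ref{whole}), after separating the acoustic from the diffusive modes as in \cite{EP}. The convolution inequalities we need are of the type found in \cite{Fin,Far}.

It follows that the kinetic solution operator converges in norm to the fluid one, which is compact. Degree theory then applies (Section \ref{nonlinear}); for its use in the fluid problem see \cite{Gal2}. Theorem \ref{main}(iii) is proved in the Appendix by a parity argument from analytic bifurcation theory \cite{Dan,BT}. The slip law of Section \ref{wake} is the one predicted by the formal asymptotic theory \cite{Son}. The resulting drag formula is known for Stokes flows with Navier slip; see \cite{Loc}.

\section{Preliminary estimates}

In Sections 2--5 we assume $\delta\le\Lambda$. Unless indicated, constants depend only on $\Omega$, $\beta$, $\Lambda$ and the cross section, and $\e$ is small in terms of these. We fix a ball $B\supset\overline\Omega$ centred at the origin.

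\subsection{The wake weight}
The function $\vr$ is $1$-Lipschitz and $\vr(x+y)\le\vr(x)+\vr(y)$. The set $\{\vr\le r\}$ lies within distance $r$ of a segment of length $\lambda r^2$, so its volume is $O(r^3(1+\lambda r))$. If $d$ is the distance from $x$ to $\R_+\uu$, then
\[
d\le\vr,\qquad|x|\le\vr+\lambda\vr^2,\qquad\vr\le1+\min\big(|x|,\sqrt{|x|/\lambda}+d\big).
\]
Hence both expressions for $1/W$ in \eqref{W} are comparable with $\la x\ra+\lambda d^2$. Also $\la x\ra^{-2}\lesssim W\lesssim\la x\ra^{-1}$, $\la x\ra^{-3}\lesssim W/\vr$ and $W(x+y)^{-1}\lesssim W(x)^{-1}+|y|^2$. Consequently
\begin{equation}\label{moderate}
V(x+y)^{-1}\lesssim V(x)^{-1}+|y|^6\qquad\text{for }V\in\{1,\,W,\,W^2,\,\la x\ra^{-6}\}.
\end{equation}
We shall also use
\[
W_1=\frac W\vr+\la x\ra^{-2}\lesssim W,\qquad W_2=W\,\frac{\log(2+\lambda\vr)}{1+\lambda\vr}\lesssim W .
\]

\begin{lemma}\label{conv}
We have $(W/\vr)*W^2\lesssim W_2$. If $\lambda>0$, then
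\[
\|W/\vr\|_{L^{7/5}}\lesssim\lambda^{-1/7},\qquad\|(W/\vr)(x-\cdot)\,W\|_{L^{7/5}}\le C_\lambda W(x).
\]
\end{lemma}

\begin{proof}
On a dyadic shell $\{\vr\simeq s\}$ the integrals of $W/\vr$ and $W^2$ are $O(s)$ and $O(s/(1+\lambda s))$. Let $r=\vr(x)\le\vr(x-y)+\vr(y)$. The region $\vr(y)\le r/2$ contributes at most $CW(x)r^{-1}\sum_{s\le r}s/(1+\lambda s)\lesssim W_2(x)$. The region $\vr(x-y)\le r/2$ contributes $O(rW(x)^2)$. In the remaining region the integrand is bounded by the sum of the values of $W^3/\vr$ at $y$ and at $x-y$. This gives $O(rW(x)^2)$ again, and $rW(x)^2\lesssim W_2(x)$.

The second bound is $\sum_ss^{1/5}(1+\lambda s)^{-2/5}\lesssim\lambda^{-1/5}$. For the third, $W(y)\lesssim W(x)$ where $\vr(y)\ge r/2$. The rest contributes at most $C_\lambda r^{-3}r^{6/7}\le C_\lambda r^{-2}$.
\end{proof}

\begin{lemma}\label{kernel}
Let $j\in\{0,1,2\}$. Let $a(t,k)$ vanish for $|k|>2$ and satisfy $|\pt_k^ia|\lesssim|k|^{j-|i|}e^{-ct|k|^2}$ for $|i|\le10$. Then the inverse Fourier transform of $\int_0^\infty e^{-it\uu\cdot k}a(t,k)\dd t$ is $O(W\vr^{-j})$.
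\end{lemma}

\begin{proof}
The piece $|k|\simeq1/s$ of $a(t,\cdot)$ has inverse transform $O(s^{-3-j}e^{-c't/s^2}\la x/s\ra^{-10})$. The sum over dyadic $s\ge1$ is $O((1+\sqrt t+|x|)^{-3-j})$. Now $\{t:1+\sqrt t+|x-t\uu|\le r\}$ is empty for $r<\vr(x)$, and has measure at most $\min(r^2,2r/\lambda)$. Sum over dyadic $r\gtrsim\vr(x)$.
\end{proof}

In the same way, a symbol supported in $|k|\le2$ with $|\pt^ia|\lesssim|k|^{j-|i|}$, $j\in\{-1,0\}$, has a kernel $O(\la x\ra^{-3-j})$.

\subsection{The collision operator}
For $j\in\mathbb Z$ let $w_j=\la\xi\ra^je^{\beta|\xi|^2}$, and let $Y_j$ be the space with norm $|\phi|_j=\operatorname*{ess\,sup}w_j|\phi|$. Thus $\|f\|_V\simeq\sup_x(V^{-1}|f|_0+|f|_6)$. We recall some classical facts; see \cite{Gra}, \cite[Ch.~7]{CIP} and \cite[Lemmas 3 and 5]{Guo}. We have $L=\nu-K$ with $\nu\simeq\la\xi\ra^\alpha$, and $L$ is self-adjoint and coercive on $\NN^\perp$. The kernel $\mathsf k$ of $K$ is continuous off the diagonal, and
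\begin{equation}\label{K}
|\mathsf k(\xi,\xi')|\frac{w_j(\xi)}{w_j(\xi')}\lesssim\frac{e^{-c|\xi-\xi'|^2}}{|\xi-\xi'|},\qquad
\int|\mathsf k(\xi,\xi')|\frac{w_j(\xi)}{w_j(\xi')}\dd\xi'\lesssim\la\xi\ra^{-1}.
\end{equation}
The same bounds hold for the gain part of $K$, and for $\beta=0$. So $K$ maps $Y_j$ into $Y_{j+1}$ and is compact on $Y_j$, and $L^{-1}$ is bounded on $Y_j\cap\NN^\perp$. The gain and loss parts of $\Gamma$ satisfy
\begin{equation}\label{Gamma}
|\nu^{-1}\Gamma^\pm(\phi,\psi)|_j\lesssim|\phi|_j|\psi|_0+|\phi|_0|\psi|_j\quad(j\ge0),\qquad
\|\nu^{-1}\Gamma^\pm(\phi,\psi)\|_{L^2}\lesssim\|\phi\|_{L^2}\|\psi\|_{L^2}.
\end{equation}
The second bound follows from the Cauchy--Schwarz inequality and the pre-postcollisional change of variables. In particular $\|\nu^{-1}\Gamma(f,g)\|_{W^2}\lesssim\|f\|_W\|g\|_W$.

Let $\sB=L^{-1}[(\xi\otimes\xi-\frac13|\xi|^2I)\sm]$ and $\sA=L^{-1}[\frac12\xi(|\xi|^2-5)\sm]$. They are even and odd in $\xi$, respectively. We have \cite{BGL}
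\begin{equation}\label{visc}
\la\sB_{ij},L\sB_{kl}\ra=\vv\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\la\sA_i,L\sA_j\ra=\tfrac52\kappa\,\delta_{ij},
\end{equation}
\begin{equation}\label{quad}
\la\sB,\Gamma(\iota\bu,\iota\bu)\ra=u\otimes u-\tfrac13|u|^2I,\qquad\la\sA,\Gamma(\iota\bu,\iota\bu)\ra=\tfrac52\theta u .
\end{equation}
We write $\P f=[a+b\cdot\xi+\frac12c(|\xi|^2-3)]\sm$ and $p=a+c$. We also set
\[
\pi f=\big(\la f,\xi\sm\ra,\ \tfrac15\la f,(|\xi|^2-5)\sm\ra\big),
\]
so that $\iota\pi$ is the orthogonal projector on the range of $\iota$.

\subsection{Transport and compactness}
Consider the problem $\e v\cdot\nabla f+\nu f=G$ in $\Omega^c$, $(1-P_\gamma)f=h$. Let $t_b\le\infty$ be the exit time of $t\mapsto x-\e tv$ from $\Omega^c$, and $x_b$ the exit point. The solution is
\begin{equation}\label{duhamel}
f=\int_0^{t_b}e^{-\nu t}G(x-\e tv,\xi)\dd t+e^{-\nu t_b}\big(h+zM^w\mu^{-1/2}\big)(x_b,\xi),
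\end{equation}
where $z=z(f)$. Taking the outgoing flux we get $z=z_0+\mathcal Kz$, with $z_0$ determined by $G$ and $h$. Since $\pt\Omega$ is $C^2$, on $\gamma_+$ we have $t_b\ge c\,v\cdot n/(\e|v|^2)$. Therefore $\mathcal K$ has norm $o(1)$ in $L^\infty(\pt\Omega)$ as $\e\to0$, even with the weight $\la(x-x_0)/\e\ra^{-3}$, for any $x_0$. So $z$ is uniquely determined. For the weights in \eqref{moderate} we obtain
\[
\|f\|_V\lesssim\|\nu^{-1}G\|_V+|h|_\gamma .
\]
Let $\cT f$ be the solution with $G=Kf$ and $h=0$, extended by zero to $\Omega$. Let $\cT_0f=\int_0^\infty e^{-\nu t}Kf(x-\e tv,\xi)\dd t$ be its analogue in $\R^3$. By \eqref{K},
\begin{equation}\label{gain}
\|\la\xi\ra\cT f\|_V+\|\la\xi\ra\cT_0f\|_V\lesssim\|f\|_V .
\end{equation}

In the next lemma we use the variable $y=(x-x_\ell)/\e_\ell$, where $\e_\ell$ is fixed or tends to zero. The operator $\cT_\ell$ is one of three: $\cT_0$; or $\cT$, with $x_\ell\in\pt\Omega$; or the analogue of $\cT$ in a half space, with $v=\xi$ and $M^w=\sqrt{2\pi}\mu$.

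\begin{lemma}\label{compact}
For sequences with $|f_\ell|\le C(1+|y|+|\xi|)^2$, consider the following properties, listed in increasing strength except for the first:
\begin{enumerate}
\item[(a)] $f_\ell\to0$ in distributions;
\item[(b)] $\operatorname*{ess\,sup}_{|\xi|\le N}|Kf_\ell|\to0$ in $L^1_{\rm loc}(\mathrm dy)$, for every $N$;
\item[(c)] $Kf_\ell\to0$ uniformly on bounded sets of $\R^6$;
\item[(d)] $f_\ell\to0$ uniformly on bounded sets of $\R^6$.
\end{enumerate}
If $f_\ell$ has property (a), (b) or (c), then $\cT_\ell f_\ell$ has property (b), (c) or (d), respectively. In particular, if $f_\ell$ satisfies (a) and $f_\ell-\cT_\ell f_\ell$ satisfies (d), then $f_\ell$ satisfies (d).
\end{lemma}

\begin{proof}
We may assume that the domains converge. Suppose (a). The traces are locally bounded, so Green's formula and the boundary condition pass to weak limits. A weak limit of $\cT_\ell f_\ell$ thus solves a transport problem with zero data, and vanishes. By the averaging lemma \cite{GLPS}, the velocity averages of $\cT_\ell f_\ell$ tend to zero in $L^1_{\rm loc}$. The functions $\mathsf k(\xi,\cdot)$, $|\xi|\le N$, form a compact subset of $L^1(\la\xi'\ra^2\mathrm d\xi')$. This gives (b).

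Suppose (b). In the integral in \eqref{duhamel}, the times $t<\tau$ and $t>1/\tau$ give a contribution which is small with $\tau$. For the other times the map $\xi\mapsto y-tv$ has Jacobian at least $\tau^3$. So the integral tends to zero in $L^1(|\xi|\le N)$, uniformly for bounded $y$, boundary points included. Hence $z_0\to0$ locally uniformly. The weighted bound on $\mathcal K$ gives the same for $z$. The kernels $\mathsf k(\xi,\cdot)$ are equi-integrable, so (c) follows.

Finally, if (c) holds, all the terms of \eqref{duhamel} tend to zero locally uniformly.
\end{proof}

We shall use the lemma as follows. Take a sequence of solutions of $v\cdot\nabla_yf+Lf=0$ obeying this bound. Suppose that the boundary recedes to infinity, or that the boundary data tend to zero. If the weak limit solves the same equations and satisfies the boundary conditions up to $o(1)$, then the convergence is locally uniform. For a receding boundary we extend by zero and use $\cT_0$; the error carries the factor $e^{-\nu t_b}$ and satisfies (d).

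\section{Estimates in the whole space}\label{whole}

Let $\E$ be the $4\times4$ fundamental solution of the Oseen system
\begin{equation}\label{oseen}
\uu\cdot\nabla u-\vv\Delta u+\nabla P=s,\qquad\nabla\cdot u=0,\qquad\uu\cdot\nabla\theta-\kappa\Delta\theta=s_4 .
\end{equation}
Its symbol has the blocks $(i\uu\cdot k+\vv|k|^2)^{-1}(I-k\otimes k/|k|^2)$ and $(i\uu\cdot k+\kappa|k|^2)^{-1}$. Lemma \ref{kernel} for $|k|\le2$ and a dyadic decomposition for $|k|\ge1$ give
\begin{equation}\label{Ebound}
|\nabla^j\E|\lesssim W\vr^{-j}+|x|^{-1-j}\mathbf 1_{|x|<1},\qquad j=0,1 .
\end{equation}
For $\P g=0$ we define $\G_0g=-\E*\nabla\cdot(\la\sB,g\ra,\frac25\la\sA,g\ra)$, with the derivative placed on $\E$. We also put
\[
[g]=\sup_{|x-y|\le1}W(x)^{-2}|x-y|^{-1/4}\big\|\nu^{-1}(g(x)-g(y))\big\|_{L^2_\xi}.
\]

\begin{proposition}\label{green}
There is a linear operator $\G_\e$ such that $f=\G_\e g$ solves $v\cdot\nabla f+\e^{-1}Lf=g$ in $\R^3$ whenever one of the right hand sides below is finite. It has the following properties.
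\begin{enumerate}
\item[(i)] $\|\G_\e g\|_W\lesssim\e^{-1}\|\nu^{-1}g\|_{\la x\ra^{-6}}$.
\item[(ii)] If $g$ is supported in a fixed ball, then $\|\G_\e g-\e^{-1}\iota\,\E*\pi g\|_{W_1}\lesssim\|g\|_{L^4_xL^2_\xi}+\e\|g\|_\infty$.
\item[(iii)] If $\P g=0$, then $\|\G_\e g\|_{W_2}+\|\iota\G_0g\|_{W_2}\lesssim\|\nu^{-1}g\|_{W^2}$, and
\[
\|\G_\e g-\iota\G_0g\|_W\lesssim\e\min\big\{|\log\e|\,\|\nu^{-1}g\|_{W^2},\ \|\nu^{-1}g\|_{W^2}+[g]\big\}.
\]
\item[(iv)] If $\P g=0$ and $\lambda>0$, then $\|\G_\e g\|_\infty\lesssim\|\nu^{-1}g\|_\infty+\lambda^{-1/7}\|\nu^{-1}g\|_{L^{7/2}_xL^2_\xi}$.
\end{enumerate}
Moreover, a solution with $g=0$ and $\sup_x|f|_0<\infty$ is a constant element of $\NN$. This also holds for $\e=1$, $\uu=0$.
\end{proposition}

\begin{proof}
Let $m=\e\uu$. The symbol of $\G_\e$ is $\e\cR(\e k)$, where $\cR(\eta)=(iv\cdot\eta+L)^{-1}$.

\step1 \emph{The resolvent.} With $\mathsf N=(\nu+iv\cdot\eta)^{-1}$ we have $\cR=\mathsf N(I-K\mathsf N)^{-1}$. The operator $K\mathsf N$ is compact on $Y_j$, is norm continuous in $(\eta,m)$, and maps $Y_j$ into $Y_{j+1}$. By \eqref{K} and the Cauchy--Schwarz inequality, its norm on $Y_j$ is at most
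\[
C\sup_\xi\Big(\int\frac{e^{-c|\xi-\xi'|^2}}{1+(v'\cdot\eta)^2}\dd\xi'\Big)^{1/2}\lesssim\la\eta\ra^{-1/2}.
\]
If $(iv\cdot\eta+L)\psi=0$, then $\psi\in\NN$, and hence $\psi=0$ unless $\eta=0$. By the Fredholm alternative, $(I-K\mathsf N)^{-1}$ is bounded on $Y_j$, uniformly for $\eta$ away from $0$. Replacing $K$ by $K-\P$, we see that $\cR_1=(iv\cdot\eta+L+\P)^{-1}$ is bounded for all $\eta$. Each derivative in $\eta$ costs at most one power of $\la\xi\ra$.

Now let $f$ be a bounded solution with $g=0$. Test the equation with the function whose Fourier transform is $\cR(-\e k)\hat\varphi$, where $\hat\varphi$ is compactly supported away from $k=0$. We find that $\hat f$ is supported at $k=0$. So $f$ does not depend on $x$, and $Lf=0$.

\step2 \emph{The regular part.} Let $\chi$ be a cutoff equal to $1$ for $|\eta|\le r_0/2$ and to $0$ for $|\eta|\ge r_0$, with $r_0$ small. Put $\cR^{\rm reg}=(1-\chi)\cR+\chi\cR_1$. We claim that, for the weights in \eqref{moderate},
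\begin{equation}\label{reg}
\|\cR^{\rm reg}(\e D)g\|_V\lesssim\|\nu^{-1}g\|_V .
\end{equation}
Write $\cR=\mathsf N\sum_{i<40}(K\mathsf N)^i+\mathsf NH$, with $H=(K\mathsf N)^{40}(I-K\mathsf N)^{-1}$. The operator $\mathsf N(\e D)$ is the transport integral, so it maps $\nu X_V$ into $X_V$. The operators $K$ and $\chi(\e D)$ are bounded on $X_V$. In a derivative of $H$ of order at most $10$, at least $30$ factors $K\mathsf N$ are not differentiated. We use eight of them for decay in $\eta$, and the others to recover the powers of $\la\xi\ra$. Thus these derivatives of $(1-\chi)H$ are $O(\la\eta\ra^{-4})$ from $Y_{j-1}$ to $Y_j$. The kernel of $(1-\chi)H$ is then $O(\la y\ra^{-10})$, and it acts boundedly by \eqref{moderate}. The term $\chi\cR_1$ is treated in the same way.

\step3 \emph{The singular part.} Let $\mathsf M=\P\cR_1\P$ and $\mathsf S=\mathsf M^{-1}-I$, as operators on $\NN$. Since $\cR^{-1}=\cR_1^{-1}-\P$,
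\[
\cR-\cR_1=\cR_1\P\,\mathsf M^{-1}\mathsf S^{-1}\,\P\cR_1 .
\]
Here $\cR_1\P$ is smooth in $\eta$ with values in every $Y_j$. By duality, $\P\cR_1$ is smooth with values in the bounded operators on $\nu L^2_\xi$. All symbols below are measured as operators from $\nu L^2_\xi$ to $Y_6$.

Write $\eta=r\omega$ with $|\omega|=1$. Call a function \emph{polar} if it is smooth in $(r,\omega)\in[0,r_0]\times S^2$, uniformly in $m$. Expanding $\cR_1$ to second order, we get
\[
\mathsf S=r\big[im\cdot\omega+i\P(\xi\cdot\omega)\P+r\mathsf D_1\big],\qquad\mathsf D_1|_{r=0}=\P(\xi\cdot\omega)L^{-1}\P^\perp(\xi\cdot\omega)\P,
\]
with $\mathsf D_1$ polar. The matrix $\P(\xi\cdot\omega)\P$ has the eigenvalues $\pm\sqrt{5/3}$ and the kernel $\{\iota(u,\theta):u\cdot\omega=0\}$. Let $\Pi(\omega)$ be the projector on this kernel, and $\Pi'=\P-\Pi$. For small $m$ and $r_0$, the block $Z=r^{-1}\Pi'\mathsf S\Pi'$ has a polar inverse on the range of $\Pi'$. Block elimination gives
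\[
\mathsf S^{-1}=r^{-1}Z^{-1}\Pi'+(\Pi-rZ^{-1}\Pi'\mathsf D_1\Pi)\,(im\cdot\eta+r^2\mathsf D)^{-1}\,(\Pi-r\Pi\mathsf D_1\Pi'Z^{-1}\Pi'),
\]
where $\mathsf D=\Pi\mathsf D_1\Pi-r\Pi\mathsf D_1\Pi'Z^{-1}\Pi'\mathsf D_1\Pi+\Pi'$. The last term only serves to make $\mathsf D$ invertible on $\NN$. By \eqref{visc}, at $r=0$ the matrix $\mathsf D$ acts as $\operatorname{diag}(\vv,\vv,\kappa)$ on the range of $\Pi$. So $\operatorname{Re}\mathsf D\ge c>0$ if $r_0$ is small. Therefore
\begin{equation}\label{sing}
\e(\cR-\cR_1)(\e k)=|k|^{-1}\mathsf Z+\e^{-1}\mathsf U\,(i\uu\cdot k+|k|^2\mathsf D)^{-1}\,\mathsf V,
\end{equation}
where $\mathsf Z,\mathsf U,\mathsf V,\mathsf D$ are polar functions evaluated at $\eta=\e k$, and
\[
\mathsf U,\mathsf V=\Pi+O(r),\qquad\mathsf V\P^\perp=-i\Pi(\xi\cdot\eta)L^{-1}\P^\perp+O(r^2),\qquad\mathsf Z\P^\perp=O(r).
\]
The leading terms of \eqref{sing} are thus $\e^{-1}\iota\hat\E\pi$ and, on $\NN^\perp$, the symbol of $\iota\G_0$.

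\step4 \emph{Conclusion.} Multiply \eqref{sing} by $\chi(\e k)$. Let $d_0$ be the difference between the result and $\e^{-1}\iota\hat\E\pi$. On $\NN^\perp$, let $d_1$ be its difference from the symbol of $\iota\G_0$. A polar function $\mathsf a=O(r^j)$ satisfies $|\pt_k^i\mathsf a(\e k)|\lesssim(\e|k|)^j|k|^{-|i|}$.

For $|k|\le2$ we write
\[
(i\uu\cdot k+|k|^2\mathsf D)^{-1}=\int_0^\infty e^{-it\uu\cdot k}e^{-t|k|^2\mathsf D}\dd t .
\]
By Duhamel's formula, $|\pt_k^ie^{-t|k|^2\mathsf D}|\lesssim|k|^{-|i|}e^{-ct|k|^2}$. The difference from the same expression with $\mathsf D|_{r=0}$ has an extra factor $\e|k|$. By Lemma \ref{kernel}, the low frequency kernels of $d_0$, $d_1$ and $\G_0$ are $O(W_1)$, $O(\e W/\vr)$ and $O(W/\vr)$, respectively.

For $|k|\ge1$ we have directly
\[
|\pt^id_0|\lesssim|k|^{-1-|i|},\qquad|\pt^id_1|\lesssim\min(\e,|k|^{-1})|k|^{-|i|}.
\]
Hence the pieces $|k|\simeq2^j$, $j\ge0$, of $d_0$, $d_1$ and $\G_0$ have kernels of mean zero, bounded by $2^{3j}\la2^jx\ra^{-10}$ times $2^{-j}$, $\min(\e,2^{-j})$ and $2^{-j}$, respectively.

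These bounds, with \eqref{reg}, \eqref{Ebound} and Lemma \ref{conv}, give (i), (iv) and the first part of (iii). For (ii), H\"older's inequality bounds the $j$-th piece by $2^{-j/4}\|g\|_{L^4_xL^2_\xi}$. For the second part of (iii), we have $\sum_j\min(\e,2^{-j})\lesssim\e|\log\e|$. If $[g]<\infty$, the mean zero property gives an extra factor $2^{-j/4}$. Finally, the equation is verified by Fourier transform when $g$ has compact support in $x$, and by truncation in general.
\end{proof}

\section{Bounded solutions in a half space}\label{half}

In this section $v=\xi$, $M^w=\sqrt{2\pi}\mu$ and $y=(y',y_3)$.

\begin{proposition}\label{liouville}
Let $\xi\cdot\nabla f+Lf=0$ in $\{y_3>0\}$, with $(1-P_\gamma)f=0$ and $\sup_y|f|_0<\infty$. Then $f$ is a constant multiple of $\sm$.
\end{proposition}

\begin{proof}
We allow complex values.

\step1 Suppose that $f=e^{ik\cdot y'}\phi(y_3,\xi)$, and let $J(y_3)=\int\xi_3|\phi|^2\dd\xi$. Then $J'=-2\la L\phi,\phi\ra$. By Lemma \ref{compact} and Proposition \ref{green}, the translates $f(y',y_3+t)$ converge along a sequence $t\to\infty$ to a constant $f_\infty\in\NN$, locally uniformly. If $k\ne0$, then $f_\infty=0$. If $k=0$, the mass flux $\la\phi,\xi_3\sm\ra$ is constant and vanishes at the wall. Then $f_\infty$ has $b_3=0$, and $\int\xi_3|f_\infty|^2\dd\xi=2\operatorname{Re}(b_3\bar p)=0$. In both cases
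\begin{equation}\label{flux}
J(0)=2\int_0^\infty\la L\phi,\phi\ra\dd y_3 .
\end{equation}
On the other hand, the boundary condition gives
\begin{equation}\label{DG}
J(0)=-\int_{\xi_3<0}|\xi_3|\,\big|\phi(0,\xi)-\sqrt{2\pi}\,z(\phi)\sm\big|^2\dd\xi .
\end{equation}
So both expressions vanish. Thus $f=\P f$ and $\xi\cdot\nabla f=0$, which forces the bounded function $f$ to be constant. By \eqref{DG} it is a multiple of $\sm$. In particular $f=0$ if $k\neq0$.

\step2 In general, suppose that some $k\ne0$ lies in the support of the Fourier transform of $f$ in $y'$. By convolution in $y'$ we obtain nonzero bounded solutions $f_\ell$ with tangential spectrum in $B(k,1/\ell)$. Normalize them by $\sup_y|f_\ell|_0=1$. Since $f_\ell=\cT f_\ell$, the gain of a power of $\la\xi\ra$ shows that the supremum is approached for bounded $\xi$. After a tangential translation it is at least $\frac12$ on the unit ball around a point $(0,t_\ell)$.

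If $t_\ell$ stays bounded, Lemma \ref{compact} gives a nonzero limit which solves the same problem. Its spectrum is $\{k\}$, so it has the form excluded in Step 1. If $t_\ell\to\infty$ along a subsequence, the translates by $(0,t_\ell)$ converge to a nonzero bounded solution in $\R^3$ with tangential spectrum $\{k\}$. This contradicts Proposition \ref{green}. Hence $f$ does not depend on $y'$, and Step 1 applies.
\end{proof}

\section{Balance laws and the $L^\infty$ estimate}\label{Linfty}

\subsection{Balance laws}
A \emph{test field} is a pair $\bphi=(\phi,\vartheta)\in W^{2,4}$ with bounded support and $\nabla\cdot\phi=0$. Put $\psi=\iota\bphi$ and $\psi_1=\sB:\nabla\phi+\sA\cdot\nabla\vartheta$, so that $L\psi_1=\xi\cdot\nabla\psi$. Let $f$ solve the equation in \eqref{lin}, with $\P g=0$. Testing with $\e^{-1}\psi+\psi_1$, we get
\begin{equation}\label{weak}
\int_{\pt\Omega}\big\la f,(v\cdot n)(\e^{-1}\psi+\psi_1)\big\ra\dd S=\int_{\Omega^c}\big[\la f,\uu\cdot\nabla\psi+v\cdot\nabla\psi_1\ra+\la g,\psi_1\ra\big]\dd x .
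\end{equation}
By \eqref{visc},
\begin{equation}\label{main-term}
\la\P f,\xi\cdot\nabla\psi_1\ra=\vv\,b\cdot\Delta\phi+\tfrac52\kappa\,c\,\Delta\vartheta .
\end{equation}
When $g=0$, the equation and the conservation of mass and momentum give
\begin{equation}\label{balance}
\P^\perp f=-\e L^{-1}(v\cdot\nabla f),\quad\ \nabla\cdot b=-\e\uu\cdot\nabla a,\quad\ \pt_ip=\e\sum_{j,l}\pt_j\pt_l\la f,v_l\sB_{ij}\ra-\e\uu\cdot\nabla b_i .
\end{equation}

Fix a radial $\rho\in C_c^\infty(B(0,1))$ with $\int\rho=1$ and $\int|x|^2\rho=0$, and let $\rho_r=r^{-3}\rho(\cdot/r)$. The next lemma is an approximate mean value property.

\begin{lemma}\label{mean}
Let $\e\le r\le1$. If $v\cdot\nabla f+\e^{-1}Lf=0$ and $|f|_0\le1$ in $B(x,2r)$, then at the point $x$
\[
|\pt_r\rho_r*\P f|_0\lesssim1+\frac\e{r^2},\qquad|\pt_r\rho_r*p|+|\nabla\rho_r*p|\lesssim\frac\e{r^2}.
\]
\end{lemma}

\begin{proof}
We have $\pt_r\rho_r=-\nabla\cdot(x\rho_r/r)$, so the bounds on $p$ follow from \eqref{balance}. The radial function $-\nabla\cdot(x\rho)$ is orthogonal to $1$ and to $|x|^2$. By Newton's theorem, applied twice, it equals $\Delta^2\chi$ with $\chi\in C_c^\infty(B(0,1))$. Hence $\pt_r\rho_r=r^3\Delta^2\chi_r$.

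Use \eqref{weak} with $\phi=r^3(\Delta-\nabla\operatorname{div})(\chi_re_i)$, and then with $\vartheta=r^3\Delta\chi_r$, both centred at $x$. These fields satisfy $\|\nabla^j\bphi\|_{L^1}\lesssim r^{1-j}$. The terms containing $\uu$ are $O(1)$. By \eqref{balance}, the term containing $\P^\perp f$ is $O(\e/r^2)$, and the gradient part of $\Delta\phi$ contributes $O(\e/r)$ to \eqref{main-term}. What remains is a fixed multiple of $\pt_r\rho_r*b_i$, respectively of $\pt_r\rho_r*c$.
\end{proof}

\subsection{The a priori estimate}

\begin{proposition}\label{apriori}
If $f\in X_W$ solves \eqref{lin} with $g=0$, then $\|f\|_W\lesssim|h|_\gamma$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\e_\ell\to0$, data with $\delta\le\Lambda$ and $\uu_\ell\to\uu$, and solutions with $\|f_\ell\|_W=1$ and $|h_\ell|_\gamma\to0$. The weight $W$ depends on $\ell$ through $\uu_\ell$. We pass to subsequences freely.

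\step1 \emph{The scale of the mean free path.} Let $x_\ell\in\overline{\Omega^c}$ be any sequence, and $d_\ell=d(x_\ell,\pt\Omega)$. The functions $f_\ell(x_\ell+\e_\ell y)/W(x_\ell)$ are $O(\la\e_\ell y\ra^2)$ in $Y_0$. A weak limit $f_*$ is a bounded solution in $\R^3$ if $d_\ell/\e_\ell\to\infty$. If $d_\ell/\e_\ell$ is bounded, it is a bounded solution in a half space, with diffuse reflection. By Propositions \ref{green} and \ref{liouville}, $f_*$ is a constant element of $\NN$, and in the second case it is a multiple of $\sm$. By Lemma \ref{compact} the convergence is locally uniform, up to the boundary. Since $x_\ell$ is arbitrary,
\begin{equation}\label{trace}
\operatorname*{ess\,sup}_{x\in\pt\Omega}\ \operatorname{dist}_{L^2_\xi}\big(f_\ell(x,\cdot),\R\sm\big)\to0 .
\end{equation}

\step2 \emph{The fluid scales.} Let $f$ be a weak limit of $f_\ell$. By \eqref{balance}, $f=\P f$ and $p$ is constant. Since $|f|_0\lesssim W$, we get $p=0$ and $f=\iota(b,c)$. By \eqref{trace} the mass flux at the wall tends to zero, so $\int b\cdot\nabla\chi=0$ for all $\chi\in C_c^1(\overline{\Omega^c})$.

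Take in \eqref{weak} a test field vanishing on $\pt\Omega$. The left side tends to zero, by \eqref{trace} and because $\psi_1\perp\NN$. So $(b,c)$ is a very weak solution of \eqref{oseen} with zero data. By Lemma \ref{veryweak}, $f=0$.

The same argument applies to $f_\ell(\bar x_\ell+r_\ell y)$, where $\bar x_\ell\in\pt\Omega$ and $\e_\ell\ll r_\ell\ll1$. The Knudsen number is now $\e_\ell/r_\ell$, and $\uu_\ell$ becomes $r_\ell\uu_\ell\to0$. After a rotation the domains are locally $\{y_3>\varphi_\ell(y')\}$, with $\varphi_\ell\to0$ in $C^2_{\rm loc}$. We only have to adapt the test fields. Let $\Theta_\ell(y)=(y',y_3+\varphi_\ell^{y_3}(y'))$, where $\varphi^t$ is the mollification of $\varphi$ at scale $t$. Then $\Theta_\ell\to\mathrm{id}$ in $C^2_{\rm loc}$, and $y_3\nabla^3\Theta_\ell\to0$ locally uniformly. Given a test field on the half space which vanishes at $y_3=0$, put
\[
\phi_\ell\circ\Theta_\ell=(\det\nabla\Theta_\ell)^{-1}\nabla\Theta_\ell\,\phi,\qquad\vartheta_\ell\circ\Theta_\ell=\vartheta .
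\]
These are test fields vanishing on the curved boundaries, with bounded gradients. Since $|\phi|\lesssim y_3$, their second derivatives converge in $L^1$. By Lemma \ref{veryweak},
\begin{equation}\label{meso}
(b_\ell,c_\ell)(\bar x_\ell+r_\ell y)\rightharpoonup0 .
\end{equation}

\step3 \emph{The far field.} Fix $r\le1$ and let $\tilde f_\ell=\rho_r*f_\ell$. Let $\zeta$ be a cutoff which vanishes on a large ball and equals $1$ outside a larger one. On the annulus between them, the moments of $\tilde f_\ell$ tend to zero with all their derivatives, by Step 2. By \eqref{balance}, on this annulus
\[
|\P^\perp\tilde f_\ell|_5=O(\e_\ell),\qquad|\la\tilde f_\ell,L\sB\ra|+|\la\tilde f_\ell,L\sA\ra|+|\tilde p_\ell-\bar p_\ell|=o(\e_\ell),
\]
with constants $\bar p_\ell\to0$. The function $\zeta\tilde f_\ell+(1-\zeta)\bar p_\ell\sm$ decays at infinity and solves the equation in $\R^3$ with source $q_\ell=(\tilde f_\ell-\bar p_\ell\sm)\,v\cdot\nabla\zeta$. So it equals $\G_{\e_\ell}q_\ell$. The bounds above give $|q_\ell|_4\to0$ and $\pi q_\ell=o(\e_\ell)$, uniformly. Apply Proposition \ref{green}(ii), with a smaller $\beta$, and \eqref{Ebound}. We obtain
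\begin{equation}\label{far}
\sup_{\{\zeta=1\}}W^{-1}|\rho_r*\P f_\ell|_0\to0 .
\end{equation}

\step4 \emph{Conclusion.} We have $\|f_\ell-\cT f_\ell\|_W\to0$. By \eqref{gain}, the supremum defining $\|f_\ell\|_W$ is approached for bounded $\xi$. We can therefore choose $x_\ell$ so that the limit $f_*$ in Step 1 is not zero. We show that this is impossible. Below, $N$ is an arbitrary large number.

Suppose $d_\ell\ge d>0$. For fixed small $r$, Step 2 and \eqref{far} give $\rho_r*\P f_\ell(x_\ell)=o(W(x_\ell))$. Integrating the first bound of Lemma \ref{mean} from $N\e_\ell$ to $r$, we find $|f_*|_0\lesssim r+1/N$. So $f_*=0$.

Suppose $d_\ell\to0$. Let $\bar x_\ell$ be the nearest boundary point, and $x_\ell(r)=\bar x_\ell-8rn(\bar x_\ell)$. For $r$ below a fixed $r_1$, the ball $B(x_\ell(r),2r)$ lies in $\Omega^c$. Integrating the second bound of Lemma \ref{mean} from $r$ to $r_1$, and using Step 2, we get
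\begin{equation}\label{pressure}
\rho_r*p_\ell(x_\ell(r))=o(1)+O(\e_\ell/r).
\end{equation}
If $d_\ell/\e_\ell$ is bounded, then $f_*$ is a multiple of $\sm$. Taking $r=N\e_\ell$ shows that it vanishes. If $d_\ell/\e_\ell\to\infty$, take $r=d_\ell/8$ in \eqref{pressure} and $r_\ell=d_\ell$ in \eqref{meso}. We obtain $\rho_{d_\ell/8}*\P f_\ell(x_\ell)\to0$. Integrating the first bound of Lemma \ref{mean} from $N\e_\ell$ to $d_\ell/8$, we conclude again that $f_*=0$.
\end{proof}

\subsection{Proof of Theorem \ref{linear}}
Uniqueness follows from Proposition \ref{apriori}. We first prove existence for $g=0$, with $\e$ fixed. Let $Z=X_{\la x\ra^{-6}}$ on $\R^3$. We have to solve $f-\cT f=f_0$, where $f_0\in Z$ is given by \eqref{duhamel} with $G=0$, extended by zero.

By Proposition \ref{green}(i), $\mathcal J=I+\e^{-1}\G_\e K$ maps $Z$ into $X_W$, and $(I-\cT_0)\mathcal J=I$. With $f=\mathcal J\phi$, the problem becomes
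\[
\phi-\mathcal C\phi=f_0,\qquad\mathcal C=(\cT-\cT_0)\mathcal J .
\]
In $\Omega^c$ the function $(\cT-\cT_0)f$ solves the transport equation without source. By \eqref{gain} its incoming values, and its values in $\Omega$, are bounded in $Y_7$. Using the factor $e^{-\nu t_b}$ we get
\begin{equation}\label{tail}
|\mathcal C\phi|\le C_\e\,(\la x\ra+\la\xi\ra)^{-7}e^{-\beta|\xi|^2}\,\|\phi\|_{\la x\ra^{-6}}.
\end{equation}

We claim that $\mathcal C^3$ is compact on $Z$. Let $\phi_\ell$ be bounded and tend weakly$^*$ to zero. A weak limit of $\mathcal J\phi_\ell$ is a decaying homogeneous solution, so $\mathcal J\phi_\ell$ has property (a) of Lemma \ref{compact}. Hence $\mathcal C\phi_\ell$ has (b), and it also tends weakly to zero. Since $\mathcal J=I+\cT_0\mathcal J$, the lemma shows that $\mathcal J$ preserves (b) and (c) for weakly null sequences. So $\mathcal C^2\phi_\ell$ has (c), and $\mathcal C^3\phi_\ell$ has (d). By \eqref{tail}, $\mathcal C^3\phi_\ell\to0$ in $Z$.

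Thus $I-\mathcal C$ is a Fredholm operator of index zero. If $\phi=\mathcal C\phi$, then $\mathcal J\phi$ vanishes in $\Omega$ and solves the homogeneous problem in $\Omega^c$. So $\mathcal J\phi=0$ and $\phi=0$. This proves existence for $g=0$. We denote the solution by $\cH_\e h$.

For general $g$, extended in any way to $\R^3$, the solution is $\cS_\e g+\cH_\e h$, where
\[
\cS_\e g=\G_\e g-\cH_\e(1-P_\gamma)\G_\e g .
\]
The estimate follows from Propositions \ref{green}(iii) and \ref{apriori}. \qed

\subsection{Comparison with the fluid problem}
Let $\cH_0\bphi$ be the solution of the homogeneous system \eqref{oseen} in $\Omega^c$ with boundary values $\bphi$. Its properties are recalled in the Appendix. The velocity part of $\bphi$ is always assumed to have zero flux through each component of $\pt\Omega$. Define
\[
\cS_0g=\iota(\G_0g-\cH_0\G_0g),\qquad\|\bu\|_*=\sup_xW(x)^{-1}\|\bu\|_{W^{1,4}(B(x,1)\cap\Omega^c)}.
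\]

\begin{proposition}\label{compare}
For $\P g=0$ we have
\begin{align}
\|\cH_\e(1-P_\gamma)\iota\bphi-\iota\cH_0\bphi\|_W&\lesssim\e\|\bphi\|_{W^{2,4}(B)},\label{c1}\\
\|\cS_\e g-\cS_0g\|_W&\lesssim\e^{1/5}\|\nu^{-1}g\|_{W^2},\label{c2}\\
\|(\cS_\e-\cS_0)\Gamma(\iota\bu,\iota\bu)\|_W&\lesssim\e\|\bu\|_*^2 .\label{c3}
\end{align}
Moreover $\|\pi\cS_0g\|_*\lesssim\|\nu^{-1}g\|_{W^2}$. If $\lambda>0$, then $\cS_0$ is compact with values in $X_W$.
\end{proposition}

\begin{proof}
By \eqref{extension}, $\cH_0\bphi=\E*\bs$, where $\bs$ is supported in $\overline\Omega$ and $\|\bs\|_{L^4}\lesssim\|\bphi\|_{W^{2,4}(B)}$. Normalize $\|\bs\|_{L^4}=1$, and let $\bs_\e=\bs\mathbf 1_{|\bs|\le1/\e}$. Then $\|\bs-\bs_\e\|_{L^2}\le\e$. The function $\tilde f=\G_\e(\e\iota\bs_\e)$ solves the homogeneous kinetic equation exactly in $\Omega^c$. By Proposition \ref{green}(ii) and \eqref{Ebound}, $\|\tilde f-\iota\cH_0\bphi\|_W\lesssim\e$. Hence $|(1-P_\gamma)(\tilde f-\iota\bphi)|_\gamma\lesssim\e$, and Proposition \ref{apriori} gives \eqref{c1}.

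Letting $\e\to0$ in \eqref{c1}, we obtain
\begin{equation}\label{maxmod}
\|\iota\cH_0\bphi\|_W\lesssim\|\bphi\|_{L^\infty(\pt\Omega)}.
\end{equation}
By mollification this extends to $\bphi=\G_0g$, whose velocity part is solenoidal. By Proposition \ref{green}(iii) and interior regularity, the $W^{1,4}$ norm of $\G_0g$ on $B(x,1)$ is $O(W(x)\|\nu^{-1}g\|_{W^2})$. With \eqref{H0}, this gives the bound on $\|\pi\cS_0g\|_*$. If $\lambda>0$, then $W_2=o(W)$ at infinity, so $\iota\G_0$ is compact. By \eqref{maxmod} so is $\cS_0$.

Next, $\cS_\e g-\cS_0g$ is the sum of
\[
(I-\cH_\e(1-P_\gamma))(\G_\e g-\iota\G_0g)\qquad\text{and}\qquad\iota\cH_0\G_0g-\cH_\e(1-P_\gamma)\iota\G_0g .
\]
The first term is controlled by Proposition \ref{green}(iii). In the second, mollify $\G_0g$ at scale $\tau$, and use \eqref{c1}, \eqref{maxmod} and $W^{1,4}\subset C^{1/4}$. We get the bound $C(\e/\tau+\tau^{1/4})\|\nu^{-1}g\|_{W^2}$, and $\tau=\e^{4/5}$ gives \eqref{c2}.

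For \eqref{c3}, extend $\bu$ to $\Omega$ in $W^{1,4}$, and let $g=\Gamma(\iota\bu,\iota\bu)$. Then $[g]+\|\G_0g\|_{W^{2,4}(B)}\lesssim\|\bu\|_*^2$, so no mollification is needed. The extension does not affect $\cS_\e g$ or $\cS_0g$, by uniqueness.
\end{proof}

\section{Construction of the non-negative solution}\label{nonlinear}

\subsection{Positivity}
The equation does not need to be modified, because the weighted bound already implies positivity.

\begin{lemma}\label{positive}
If $f$ solves \eqref{Bf}, $\|f\|_\infty\le A$ and $\e\le\e_0(A)$, then $F\ge0$.
\end{lemma}

\begin{proof}
We have $F>0$ for $|\xi|\le N_\e$, where $N_\e\to\infty$ as $\e\to0$. The collision frequency of $F$ is at least $\nu/2$. The outgoing mass flux is positive, so $F>0$ on $\gamma_-$. Let $F^-=\max(-F,0)$. Then $\psi=\mu^{-1/2}F^-$ is bounded in $Y_0$ and supported in $|\xi|\ge N_\e$. Moreover
\[
Q^+(F,F)\ge-Q^+(|F|,F^-)-Q^+(F^-,|F|),\qquad|F|\le\mu+\e\sm|f| .
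\]
Integrate along the characteristics. Use \eqref{K} for the gain part of $K$, and \eqref{Gamma}. We get $\sup_x|\psi|_0\le C(N_\e^{-1}+\e A)\sup_x|\psi|_0$. So $\psi=0$.
\end{proof}

\subsection{The fixed point problem}
By Theorem \ref{linear}, the solutions of \eqref{Bf} in $X_W$ are the fixed points of
\[
\Phi_\e(f)=\cH_\e h_\e+\cS_\e\Gamma(f,f).
\]
By \eqref{quad} and Lemma \ref{veryweak}, $\iota\Sigma$ is the set of fixed points of
\[
\Phi_0(f)=\iota\cH_0\bphi_w+\cS_0\Gamma(f,f).
\]
The Maxwellian $M_{1/T_w,\e u_w,T_w}$ satisfies the boundary condition in \eqref{B}. Expanding it around $\mu$, we find $|h_\e-(1-P_\gamma)\iota\bphi_w|_\gamma\lesssim\e\delta^2$. Put $\cE=\Phi_\e-\Phi_0$. For $\|f\|_W,\|f'\|_W\le A$, Proposition \ref{compare} gives
\begin{equation}\label{E}
\begin{gathered}
\|\cE f\|_W\lesssim\e\delta+\e^{1/5}A^2,\qquad\|\cE f-\cE f'\|_W\lesssim\e^{1/5}A\|f-f'\|_W,\\
\|\cE(\Phi_0f)\|_W\lesssim\e\big[\delta+(\delta+A^2)^2\big].
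\end{gathered}
\end{equation}
The last bound uses $\|\pi\Phi_0f\|_*\lesssim\delta+A^2$.

\begin{proof}[Proof of Theorem \ref{small}]
Take $\Lambda=1$. For small $\delta$, the maps $\Phi_0$ and $\Phi_\e$ are contractions with constant $\frac12$ on a fixed small ball. Their fixed points $\iota\bu$ and $f$ have norm $O(\delta)$. By \eqref{E}, $\|f-\iota\bu\|_W\le2\|\cE(\iota\bu)\|_W\lesssim\delta\e$. Lemma \ref{positive} gives $F\ge0$.

Let now $\delta=\lambda>0$. Since $\|W\|_{L^{7/2}}\le C$, our solution lies in the stated class. Let $f'$ be another solution in that class, and put $g=\Gamma(f+f',f-f')$. By \eqref{Gamma} and Proposition \ref{green}(iv),
\[
\|\G_\e g\|_\infty\lesssim\lambda^{1/2-1/7}\|f-f'\|_\infty .
\]
The function $\phi=f-f'-\G_\e g$ is a bounded homogeneous solution in $\Omega^c$. Let $\zeta$ be a cutoff as in Section \ref{Linfty}. Then $\zeta\phi-\G_\e(\phi\,v\cdot\nabla\zeta)$ is constant. The constant is zero, because the translates of $f-f'$, of $g$, and hence of $\G_\e g$ tend weakly to zero at infinity. So $\phi\in X_W$, for a smaller $\beta$. By uniqueness, $\phi=-\cH_\e(1-P_\gamma)\G_\e g$. Therefore $\|f-f'\|_\infty\lesssim\lambda^{5/14}\|f-f'\|_\infty$, and $f=f'$.
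\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\lambda>0$, the map $\Phi_0$ is compact. Positivity follows from Lemma \ref{positive}.

\step1 \emph{Existence.} Replace $\bphi_w$ by $t\bphi_w$, with $0\le t\le1$. By Proposition \ref{bounded} the fixed points of $\Phi_0$ remain in a bounded set. For $t=0$ the only fixed point is $0$, where the derivative of $\Phi_0$ vanishes. So, for large $A$, the Leray--Schauder degree of $I-\Phi_0$ on the ball $\{\|f\|_W<A\}$ is $1$.

By \eqref{E}, for $y$ in a bounded set and small $\e$, the equation $f=y+\cE f$ can be solved by contraction. Its solution $J_\e y$ is continuous in $y$, and $J_\e y-y\to0$ uniformly. Thus $J_\e\Phi_0$ is compact and uniformly close to $\Phi_0$. It therefore has a fixed point in the ball, and this is a fixed point of $\Phi_\e$.

\step2 \emph{Distance from $\Sigma$.} Let $f=\Phi_\e f$ and $\|f\|_W\le A$. Then
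\[
f-\Phi_0f=\cE(\Phi_0f)+[\cE f-\cE(\Phi_0f)],
\]
and \eqref{E} gives $\|f-\Phi_0f\|_W\le C\e$. By compactness, $f$ is close to the compact set $\iota\Sigma$ when $\e$ is small. It thus suffices to work near one point $f_*\in\iota\Sigma$.

Choose a finite rank operator $\Pi$ such that $I-\Phi_0'(f_*)+\Pi$ is invertible. Then $f\mapsto f-\Phi_0f+\Pi(f-f_*)$ has an analytic local inverse $\Psi$. On the range of $\Pi$ consider the analytic map
\begin{equation}\label{LS}
H(y)=y-\Pi(\Psi(y)-f_*)=(I-\Phi_0)(\Psi(y)).
\end{equation}
For $y=\Pi(f-f_*)$ we have $\|f-\Psi(y)\|_W\le C\e$, and hence $|H(y)|\le C\e$. The \L ojasiewicz inequality \cite{Loj} states that $\operatorname{dist}(y,H^{-1}(0))\le C|H(y)|^\sigma$ near $0$, for some $\sigma\in(0,1]$. Since $\Psi$ maps $H^{-1}(0)$ into $\iota\Sigma$, this proves (i).

\step3 \emph{Nondegenerate flows.} An element of the kernel of $I-\Phi_0'(\iota\bu)$ has the form $\iota(w,\vartheta)$, where $w$ solves \eqref{LNS} and vanishes on $\pt\Omega$. If $\bu$ is nondegenerate, then $w=0$. In that case $U\cdot\nabla\vartheta=\kappa\Delta\vartheta$, and $\vartheta=0$ by the maximum principle. So $I-\Phi_0'(\iota\bu)$ is invertible. By \eqref{E}, the map
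\[
f\mapsto f-(I-\Phi_0'(\iota\bu))^{-1}(f-\Phi_\e f)
\]
is a contraction on a fixed small ball around $\iota\bu$, and it moves the centre by $O(\e)$. This proves (ii). Part (iii) is Proposition \ref{generic}.
\end{proof}

\section{Wake and drag}\label{wake}

In this section we prove Theorem \ref{drag}. We decrease $\beta$ whenever necessary.

\subsection{The far field}
With $\zeta$ as before, $\zeta f=\G_\e(\zeta\Gamma(f,f))+\G_\e q$, where $q=f\,v\cdot\nabla\zeta$. By Proposition \ref{green} and \eqref{Ebound}, for fixed $\e$ and large $|x|$,
\[
\pi f(x)=\e^{-1}\E(x)\int\pi q\dd y+O(W_1+W_2).
\]
By conservation of momentum, the velocity part of $\int\pi q$ equals $-\int_{\pt\Omega}\la f,(v\cdot n)\xi\sm\ra\dd S$. This is $-\e\FF_\e$, because $F$ has no mass flux at the wall and $\int_{\pt\Omega}n\dd S=0$. So (i) holds.

In the same way, \eqref{nlextension} and the divergence theorem in $\Omega$ give the classical expansion
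\begin{equation}\label{fluidfar}
u(x)=-\E(x)\FF_0+O(W_1+W_2).
\end{equation}

\subsection{The slip coefficient}
In the setting of Section \ref{half}, consider Kramers' problem
\begin{equation}\label{kramers}
\xi\cdot\nabla\Psi+L\Psi=-\xi_1\xi_3\sm,\qquad(1-P_\gamma)\Psi=0,\qquad\sup_y|\Psi|_0<\infty .
\end{equation}
It has a solution $\Psi=\varphi-\sB_{13}$. Indeed, take $\delta=0$ and blow up $\cH_\e(1-P_\gamma)\sB_{13}$ at a boundary point where $n=-e_3$; then $\varphi$ is a weak limit. By Proposition \ref{liouville}, $\Psi$ is unique up to a multiple of $\sm$. A tangential translation changes $\Psi$ by such a multiple. The multiple is a bounded additive function of the translation, so it is zero. Hence $\Psi=\Psi(y_3,\xi)$. Define
\[
\kk=\vv^{-1}\la\Psi(0),\xi_3\sB_{13}\ra .
\]
By reflection in $\xi_2$, $\la\Psi(0),\xi_3\sB_{23}\ra=0$.

We show that $\kk>0$. The function $\varphi$ is a bounded homogeneous solution with zero mass flux, so it satisfies \eqref{flux}. The function $\Psi$ satisfies \eqref{DG}. Since $\sB_{13}$ is even,
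\[
2\vv\kk=\int\xi_3\varphi(0)^2\dd\xi-\int\xi_3\Psi(0)^2\dd\xi
\]
is the sum of two non-negative terms. If both vanished, $\varphi(0)$ and $\Psi(0)$ would lie in $\NN$. Then so would $\sB_{13}$, which is false.

\subsection{The first correction}
We now work in the frame of the wall. Thus in this subsection $\xi=v$ and $\mu=M_{1,0,1}$. Write $F=\mu+\e\sm\,\mathsf f$ and $\mathsf f=U\cdot v\sm+\e R_\e$. By \eqref{rate}, $\sup_x|R_\e|_0\le C$. Moreover
\begin{equation}\label{Req}
\e v\cdot\nabla R_\e+LR_\e=\Gamma(\mathsf f,\mathsf f)-L\sB:\nabla U,\qquad(1-P_\gamma)R_\e=0 .
\end{equation}
We have $\la R_\e,v\sm\ra=\e^{-1}(b_\e-u)+O(\e W)$. This field is $O(W)$, is solenoidal, and has no normal component at the wall.

Let $R_0$ be a weak limit of $R_\e$, and $u_1=\la R_0,v\sm\ra$. By \eqref{Req}, $LR_0$ is even in $v$. So the odd part of $R_0$ is $u_1\cdot v\sm$.

Next we consider the traces. Since $U\in W^{2,4}_{\rm loc}(\overline{\Omega^c})$, the gradient of $U$ is continuous up to the wall. There $U=0$, and $\tau=-\pt_nU$ is tangential. Blow up \eqref{Req} at the scale $\e$, at points $x_\e\to x_0$ of $\pt\Omega$, with $n(x_0)=-e_3$. Every weak limit solves \eqref{kramers} with the source $-(\tau(x_0)\cdot\xi)\xi_3\sm$, and the traces converge weakly. Consider the tangential part of $\la R_\e,(v\cdot n)\sB n\ra$. By uniqueness and rotation invariance, its averages over boundary discs of radius $\e$ converge to $\vv\kk\tau$, uniformly in the centre. Hence it converges weakly to $\vv\kk\tau$ on $\pt\Omega$.

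Let $(\phi,0)$ be a test field equal on $\pt\Omega$ to a constant vector $e'$. Then $\pt_n\phi$ is tangential, and $\sB:\nabla\phi=\pt_n\phi\cdot\sB n$ on $\pt\Omega$. Write \eqref{weak} for $\mathsf f$, with $\uu=0$ and $g=\Gamma(\mathsf f,\mathsf f)$. The term with $\e^{-1}\psi$ equals $e'\cdot\FF_\e$. Subtract the identity
\[
e'\cdot\FF_0=\int_{\Omega^c}\big[\vv\,U\cdot\Delta\phi+U\otimes U:\nabla\phi\big]\dd x
\]
and divide by $\e$. In the limit only the odd part of $R_0$ contributes to the volume terms. By \eqref{quad} and \eqref{main-term}, $\e^{-1}(\FF_\e-\FF_0)$ tends to the vector $\FF_1$ given by
\begin{equation}\label{F1}
e'\cdot\FF_1=\int_{\Omega^c}\big[\vv\,u_1\cdot\Delta\phi+(U\otimes u_1+u_1\otimes U):\nabla\phi\big]\dd x+\vv\kk\int_{\pt\Omega}\pt_nU\cdot\pt_n\phi\dd S .
\end{equation}
For $e'=0$, this is the very weak form of \eqref{LNS} with $u_1=-\kk\pt_nU$. By Lemma \ref{veryweak}, the difference $w$ of two such solutions satisfies $\iota(w,0)=\Phi_0'(\iota\bu)\iota(w,0)$. So $w=0$, and the whole family converges. This proves (ii).

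\subsection{Small Reynolds number}
For small $\lambda$, the flow of Theorem \ref{small} is the only element of $\Sigma$ and is nondegenerate; see the proof of Proposition \ref{generic}. By Theorem \ref{small}, $|u|+|u_1|\le C\lambda W$. By local regularity and Lemma \ref{veryweak}, $U/\lambda\to U_S$ in $C^1_{\rm loc}(\overline{\Omega^c})$ as $\lambda\to0$. Let $w$ be a weak limit of $u_1/\lambda$. Then \eqref{F1} with $e'=e$ gives
\[
\lim\lambda^{-1}e\cdot\FF_1=\vv\int_{\Omega^c}w\cdot\Delta\phi\dd x+\vv\kk\int_{\pt\Omega}\pt_nU_S\cdot\pt_n\phi\dd S .
\]
Take for $\phi$ the truncations of $e-U_S$ used in the proof of Lemma \ref{veryweak}. Since $\Delta U_S$ is a gradient, the first integral tends to zero. This gives the formula in (iii). The argument also works if $e$ varies with $\lambda$, so the $o(\lambda)$ is uniform in $e$.

The integral $\int_{\pt\Omega}|\pt_nU_S|^2$ is positive. Otherwise the harmonic field $\operatorname{curl}U_S$ would vanish on $\pt\Omega$ and at infinity, hence everywhere. Then $U_S$ would be harmonic with zero Cauchy data, which is impossible.

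Fix a small $\lambda$, so that $e\cdot\FF_1<0$. The explicit form of the Oseen tensor \cite[VII.3]{Gal} gives $e\cdot\E(te)\FF=(4\pi\vv t)^{-1}e\cdot\FF+O(t^{-2})$ as $t\to\infty$. By \eqref{Ebound}, for small $\e$,
\[
|\E(x)(\FF_\e-\FF_0)|\ge c\,\e/t\qquad\text{if }|x-te|\le c\sqrt t\text{ and }t\text{ is large}.
\]
In this region $W\simeq1/t$ and $W_1+W_2=o(1/t)$. By (i) and \eqref{fluidfar}, $|b_\e-u|\ge c\,\e W$ there, for $t$ large depending on $\e$. The region has a cross section of area $\simeq t$, so $W$ is not square integrable on it. The proof of Theorem \ref{drag} is complete. \qed

\appendix
\section{The fluid problem}

We use the following classical results, from \cite[Chapters III--V and VII]{Gal}. For data with zero fluxes, the homogeneous system \eqref{oseen} has a unique solution $\bw=\cH_0\bphi$ with $\nabla\bw\in L^2$ and $\bw\in L^6$. The energy estimate and the local Stokes estimates give, uniformly for $\lambda\le\Lambda$,
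\begin{equation}\label{H0}
\|\nabla\bw\|_{L^2}+\|\bw\|_{W^{j,4}(B\setminus\Omega)}+\|\bw\|_*\lesssim\|\bphi\|_{W^{j,4}(B)},\qquad j=1,2 .
\end{equation}
The bound on $\|\bw\|_*$ follows from \eqref{Ebound}, after a cutoff with Bogovskii's correction of the divergence. The interior estimates hold without a pressure term \cite{ST}.

If $j=2$, extend $\bw$ to $\Omega$ in $W^{2,4}$ and the pressure in $W^{1,4}$, and correct the divergence inside $\Omega$. The extension solves \eqref{oseen} in $\R^3$, with a source supported in $\overline\Omega$. Thus
\begin{equation}\label{extension}
\cH_0\bphi=\E*\bs,\qquad\operatorname{supp}\bs\subset\overline\Omega,\qquad\|\bs\|_{L^4}\lesssim\|\bphi\|_{W^{2,4}(B)}.
\end{equation}
For $\bu\in\Sigma$ the same extension gives, with another source $\bs\in L^4(\Omega)$,
\begin{equation}\label{nlextension}
\bu=\E*\bs-\E*\nabla\cdot(u\otimes\bu).
\end{equation}

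\begin{lemma}\label{veryweak}
Let $D=\Omega^c$ and $|\bu|\lesssim W$; or let $D$ be a half space, $\uu=0$ and $\bu$ bounded. Suppose that
\[
\int_Du\cdot\nabla\chi=0,\qquad\int_Du\cdot(\uu\cdot\nabla+\vv\Delta)\phi=0,\qquad\int_D\theta\,(\uu\cdot\nabla+\kappa\Delta)\vartheta=0
\]
for all $\chi\in C^1_c(\overline D)$ and all test fields vanishing on $\pt D$. Then $\bu=0$.
\end{lemma}

\begin{proof}
Given $\psi\in C_c^\infty(D)$, solve $(\uu\cdot\nabla+\vv\Delta)\phi+\nabla q=\psi$, $\nabla\cdot\phi=0$, $\phi|_{\pt D}=0$. Cut off $\phi$ and $q$ at $|x|\simeq R$. Correct the divergence by Bogovskii's operator on $A_R=D\cap\{R<|x|<2R\}$. The hypotheses then give
\[
\Big|\int_Du\cdot\psi\Big|\lesssim\|u\|_{L^2(A_R)}\,\big\|R^{-2}|\phi|+R^{-1}(|\nabla\phi|+|q|+\lambda|\phi|)\big\|_{L^2(A_R)}.
\]
In $\Omega^c$ we have $\phi=O(|x|^{-1})$ and $\nabla\phi,q\in L^2$. So the second factor is $O(R^{-1}+\lambda R^{-1/2})$. The first is $O(R^{1/2})$ if $\lambda=0$, and $O(\sqrt{\log R})$ if $\lambda>0$. In the half space, the explicit Green tensor \cite{Bla} gives $\phi=O(|x|^{-2})$ and $|\nabla\phi|+|q|=O(|x|^{-3})$. The product is then $O(R^{-1})$. Hence $u=0$. The argument for $\theta$ is the same, without the pressure.
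\end{proof}

\begin{proposition}\label{bounded}
Let $\uu\ne0$. Consider \eqref{NS} with the data $(s\uu,su_w,\theta_w)$, and with the boundary values of $\bu$ multiplied by $t\in[0,1]$. If $s$ ranges in a compact subset of $(0,\infty)$, then the solutions with $|\bu|\lesssim W$ satisfy $|\bu|\le CW$, with one constant $C$. For $t=0$ the only such solution is $\bu=0$.
\end{proposition}

\begin{proof}
These solutions have $\nabla u\in L^2$, by Plancherel's theorem for $\G_0$ and by \eqref{H0}. When the velocity at infinity is not zero, every solution with $\nabla u\in L^2$ and $u\in L^6$ lies in $L^4$ and satisfies the energy equality; see \cite{Bab} and \cite[X.6, X.7]{Gal}. This reads
\begin{equation}\label{energy}
\vv\int\nabla u:\nabla(u-a)=\int(U\cdot\nabla u)\cdot a-\frac12\int_{\pt\Omega}(U\cdot n)|u|^2,
\end{equation}
where $a$ is any compactly supported solenoidal extension of the boundary values. For $t=0$ it gives $u=0$. The maximum principle gives $|\theta|\le t\max|\theta_w|$. With Hopf's choice of $a$, \eqref{energy} bounds $\|\nabla u\|_{L^2}$ uniformly.

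Take any sequence $\bu_\ell$ of solutions. It suffices to bound a subsequence. We may assume that the parameters converge, and that $u_\ell$ converges weakly to a solution $u$. Comparing \eqref{energy} for $u_\ell$ and for $u$, we see that $\nabla u_\ell\to\nabla u$ strongly in $L^2$. So $u_\ell\to u$ in $L^6$. By local regularity the convergence is uniform, and the sources $\bs_\ell$ in \eqref{nlextension} are bounded in $L^4$.

By \eqref{Ebound}, $\E\in L^{2,\infty}$. Young's inequality in \eqref{nlextension} gives
\[
\|u_\ell\|_{L^3}\le C_R+C\|\nabla u_\ell\|_{L^2(|x|>R)}\|u_\ell\|_{L^3}.
\]
So $u_\ell$ is bounded in $L^3$. By interpolation, it is uniformly small in $L^{7/2}\cap L^\infty$ on $\{|x|>R\}$ when $R$ is large. Now \eqref{nlextension}, \eqref{Ebound} and Lemma \ref{conv} give
\[
\sup W^{-1}|\bu_\ell|\le C_R+C\|u_\ell\|_{L^{7/2}\cap L^\infty(|x|>R)}\,\sup W^{-1}|\bu_\ell| .
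\]
The last term can be absorbed.
\end{proof}

\begin{proposition}\label{generic}
Let $\uu\ne0$. Let $N(s)$ be the number of nondegenerate solutions for the data $(s\uu,su_w,\theta_w)$. Then $N(s)$ is finite and odd for all $s>0$ outside a set which has finitely many points in each bounded interval.
\end{proposition}

\begin{proof}
For given $u$, the temperature exists and is unique, by the Fredholm alternative and the maximum principle. So we consider only the velocity.

\step1 For small $s$, the velocity $u$ of Theorem \ref{small}, with $\theta_w=0$, satisfies $|u|\lesssim s/\la x\ra$. Let $w$ be its difference from another solution, or a solution of \eqref{LNS} vanishing on $\pt\Omega$. The energy equality and Hardy's inequality give $\|\nabla w\|_{L^2}^2\lesssim s\|\nabla w\|_{L^2}^2$. So $w=0$, and $N(s)=1$.

\step2 Put $U=s(\uu+w)$. Then $w$ solves the problem with data $(\uu,u_w)$ and viscosity $\vv/s$. The weight can now be kept fixed. The bounds \eqref{Ebound} and \eqref{H0} hold for complex viscosities with positive real part, locally uniformly and with the same proofs. Hence $\G_0$ and $\cH_0$ depend analytically on $s$ in operator norm.

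The problem thus takes the form $w=\Phi(s,w)$, in the space of continuous fields with norm $\sup W^{-1}|w|$. The map $\Phi$ is analytic, and it is compact in $w$. By Proposition \ref{bounded}, the solution set is compact over compact intervals of $s$.

\step3 Near a solution $(s_0,w_0)$, the reduction \eqref{LS} gives an equivalent analytic equation $H(s,y)=0$, with $y,H\in\R^d$. The nondegenerate solutions correspond to the zeros with $\det\pt_yH\ne0$.

The complex germ $\{H=0\}$ has finitely many irreducible components. Consider those on which $\det\pt_yH$ is not identically zero. By the implicit function theorem they are curves, on which $s$ is not constant. Near the centre, the determinant can vanish on them only at the centre itself. If such a curve has real points accumulating at the centre, it is invariant under complex conjugation. Its real points then form exactly two half-branches, by Puiseux's parametrization \cite[Ch.~7]{BT}. Along each half-branch $s$ is strictly monotone.

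So the nondegenerate solutions near $(s_0,w_0)$, apart from the centre, form an even number of half-branches. Cover the solutions at $s=s_0$ by finitely many such neighbourhoods. We find that $N$ is finite and constant on a small interval on each side of $s_0$, and that the two values have the same parity. Since $s_0>0$ is arbitrary, the claim follows from Step 1.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} K. Abe; Y. Giga: \textit{Analyticity of the Stokes semigroup in spaces of bounded functions}, Acta Math. {\bf 211}, 1--46 (2013).
\bibitem{AL} M. Avellaneda; F.-H. Lin: \textit{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. {\bf 40}, 803--847 (1987).
\bibitem{Bab} K. I. Babenko: \textit{On stationary solutions of the problem of flow past a body of a viscous incompressible fluid}, Math. USSR Sb. {\bf 20}, 1--25 (1973).
\bibitem{BCN} C. Bardos; R. Caflisch; B. Nicolaenko: \textit{The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas}, Comm. Pure Appl. Math. {\bf 39}, 323--352 (1986).
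\bibitem{BGL} C. Bardos; F. Golse; D. Levermore: \textit{Fluid dynamic limits of kinetic equations I}, J. Stat. Phys. {\bf 63}, 323--344 (1991).
\bibitem{Bla} J. R. Blake: \textit{A note on the image system for a stokeslet in a no-slip boundary}, Proc. Cambridge Philos. Soc. {\bf 70}, 303--310 (1971).
\bibitem{BT} B. Buffoni; J. Toland: \textit{Analytic Theory of Global Bifurcation}, Princeton University Press (2003).
\bibitem{CIP} C. Cercignani; R. Illner; M. Pulvirenti: \textit{The Mathematical Theory of Dilute Gases}, Springer (1994).
\bibitem{Dan} E. N. Dancer: \textit{Global structure of the solutions of non-linear real analytic eigenvalue problems}, Proc. London Math. Soc. {\bf 27}, 747--765 (1973).
\bibitem{DNZ} H. Dong; J. Ni; Z. Zhang: \textit{Macroscopic Lorentz estimates with application to the Navier--Stokes limit of 3D exterior kinetic gas flows}, arXiv:2612.44791.
\bibitem{EP} R. Ellis; M. Pinsky: \textit{The first and second fluid approximations to the linearized Boltzmann equation}, J. Math. Pures Appl. {\bf 54}, 125--156 (1975).
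\bibitem{EGKM} R. Esposito; Y. Guo; C. Kim; R. Marra: \textit{Stationary solutions to the Boltzmann equation in the hydrodynamic limit}, Ann. PDE {\bf 4}, no. 1 (2018).
\bibitem{EGM} R. Esposito; Y. Guo; R. Marra: \textit{Hydrodynamic limit of a kinetic gas flow past an obstacle}, Comm. Math. Phys. {\bf 364}, 765--823 (2018); arXiv:1702.05656.
\bibitem{Far} R. Farwig: \textit{The stationary exterior 3D-problem of Oseen and Navier--Stokes equations in anisotropically weighted Sobolev spaces}, Math. Z. {\bf 211}, 409--447 (1992).
\bibitem{Fin} R. Finn: \textit{On the exterior stationary problem for the Navier--Stokes equations, and associated perturbation problems}, Arch. Rational Mech. Anal. {\bf 19}, 363--406 (1965).
\bibitem{Gal} G. P. Galdi: \textit{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer (2011).
\bibitem{Gal2} G. P. Galdi: \textit{Further properties of steady-state solutions to the Navier--Stokes problem past a three-dimensional obstacle}, J. Math. Phys. {\bf 48}, 065207 (2007).
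\bibitem{GLPS} F. Golse; P.-L. Lions; B. Perthame; R. Sentis: \textit{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. {\bf 76}, 110--125 (1988).
\bibitem{Gra} H. Grad: \textit{Asymptotic theory of the Boltzmann equation II}, in Rarefied Gas Dynamics, vol. I, 26--59, Academic Press (1963).
\bibitem{Guo} Y. Guo: \textit{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Rational Mech. Anal. {\bf 197}, 713--809 (2010).
\bibitem{GJ} Y. Guo; J. Jung: \textit{Diffusive expansion of the Boltzmann equation for the flow past an obstacle}, arXiv:2410.22503.
\bibitem{Ler} J. Leray: \textit{\'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique}, J. Math. Pures Appl. {\bf 12}, 1--82 (1933).
\bibitem{Loc} D. A. Lockerby: \textit{First-order analysis of slip flow at the microscale and nanoscale}, arXiv:2311.00398.
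\bibitem{Loj} S. \L ojasiewicz: \textit{Sur le probl\`eme de la division}, Studia Math. {\bf 18}, 87--136 (1959).
\bibitem{Mas} N. Maslova: \textit{Nonlinear Evolution Equations}, World Scientific (1993).
\bibitem{OW} Z. Ouyang; L. Wu: \textit{Diffusive limit of the Boltzmann equation in bounded domains}, arXiv:2304.01129.
\bibitem{Son} Y. Sone: \textit{Kinetic Theory and Fluid Dynamics}, Birkh\"auser (2002).
\bibitem{ST} V. \v Sver\'ak; T.-P. Tsai: \textit{On the spatial decay of 3-D steady-state Navier--Stokes flows}, Comm. Partial Differential Equations {\bf 25}, 2107--2117 (2000).
\bibitem{UA} S. Ukai; K. Asano: \textit{Steady solutions of the Boltzmann equation for a gas flow past an obstacle. I. Existence}, Arch. Rational Mech. Anal. {\bf 84}, 249--291 (1983).
\bibitem{UYZ} S. Ukai; T. Yang; H. Zhao: \textit{Stationary solutions to the exterior problems for the Boltzmann equation. I. Existence}, Discrete Contin. Dyn. Syst. {\bf 23}, 495--520 (2009).
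\end{thebibliography}
\end{document}
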